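\documentclass[10pt]{amsart}
\usepackage{times,amssymb,url}
\newtheorem{teor}{Theorem}[section]
\newtheorem{lem}[teor]{Lemma}
\newtheorem{prop}[teor]{Proposition}
\newtheorem{cor}[teor]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[teor]{Remark}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Li}{Li}

\begin{document}
\title[Normal bases in almost linear time]{Deterministic construction of normal bases of finite fields in almost linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We give a deterministic algorithm that, from $n$ and a prime $p$, constructs the field $\bbF_{p^n}$ together with a normal basis and a fast multiplication in that basis. Under the generalized Riemann hypothesis it takes time $n^{1+\eps}(\log p)^{O(1)}$ for all $n$ and $p$. Without any hypothesis, for fixed $p$ it takes time $n^{1+\eps}$ for almost all $n$, and also for every odd $n$ prime to $p$ that has no Wieferich prime divisor. Even for the construction of an irreducible polynomial, such bounds were previously available only for randomized algorithms or for special degrees.
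\end{abstract}
\maketitle

\section{Introduction}
An element of $\bbF_{p^n}$ is {\em normal\/} if its $n$ conjugates are linearly independent over $\bbF_p$; the conjugates then form a {\em normal basis}. (Definitions and conventions are collected in the next section.) The group $C(n,p)$ of invertible $n\times n$ circulant matrices over $\bbF_p$ permutes the normal elements simply transitively. Chan, Hollmann and Pasechnik \cite{CHP} identified a quotient of $C(n,p)$ with the critical group of the generalized de Bruijn graph $\mathrm{DB}(n,p)$, and expressed the hope for a new deterministic construction of normal bases. Since circulants lead from one normal basis to all the others, the difficulty lies in producing the first one, together with the field itself.

This problem has a long history. Shoup \cite{Sho} constructs an irreducible polynomial of degree $n$ deterministically, in time about $n^4$ for fixed $p$. Adleman and Lenstra \cite{AL} do so in time polynomial in $n$ and $\log p$ under the generalized Riemann hypothesis (GRH); the recently announced factoring algorithm \cite{OAI}, combined with \cite{Sho}, would give polynomial time without it. In a field that is already given, a normal element can be found in deterministic polynomial time \cite{Len}, and the recent algorithm of Giesbrecht, Jamshidpey and Schost \cite{GJS} takes time about $n^2$. Couveignes and Lercier \cite{CL} construct irreducible polynomials in time $n^{1+o(1)}$, but by a randomized search for an elliptic curve. Couveignes and Ezome \cite{CE} showed that quasi-linear multiplication algorithms exist for all normal bases.

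Here we construct an irreducible polynomial, a normal basis and a fast multiplication deterministically, in time $n^{1+\eps}$. Since the output has $n$ coefficients, the exponent $1$ cannot be lowered. The bound holds for all $n$ under GRH, and unconditionally for almost all $n$ when $p$ is fixed. We do not obtain it unconditionally for every $n$: an exception must be divisible by a prime power for which two quite different constructions both fail.

Like \cite{AL} and \cite{LP}, we use Gauss periods modulo a prime $r=nk+1$. One expects that $k$ can be taken very small, but even GRH only provides $k$ of size about $n$. The usual arithmetic with periods \cite{GGPS} takes place modulo $X^r-1$, so its provable cost is about $n^2$. We remove the factor $k$. The $n$ periods are computed as real numbers from only $n$ factorials modulo $r$, and all further work uses these $n$ numbers.

Several ingredients are borrowed. Computing in a number field through its embeddings is standard, and is the arithmetic analogue of the method of \cite{CE}. The congruence between Jacobi sums and binomial coefficients is classical \cite{BEW}, and the evaluation of factorials is Strassen's \cite{Str}. Lemma~\ref{Lmom} is a transposed form of the multipoint evaluation of Kedlaya and Umans \cite{KU}. The element in Lemma~\ref{Lwild} is of the kind used in \cite{Leo} and \cite{FGS}. The analytic input comes from \cite{Ser} and \cite{Mik}.

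\section{Preliminaries}\label{Sprel}
We write $\bbZ_N$ for the integers modulo $N$, and put $\ee(x)=\exp(2\pi ix)$ and $\zeta_N=\ee(1/N)$. All algorithms are deterministic, and time is counted in bit operations on a random access machine. The notation $O^*(X)$ stands for $O(X(\log 2np)^c)$, where $c$ is an absolute constant. Implied constants may depend on $\eps$.

We use the following facts without comment. Primality can be tested in polynomial time \cite{AKS}. Over a prime field, polynomial multiplication, division, extended gcd, multipoint evaluation and interpolation take linear time up to logarithmic factors. So does finding a linear recurrence of order at most $N$ from $2N$ terms \cite{GG}. A discrete Fourier transform (DFT) of length $N$ with entries of size at most $2^P$ can be computed within $2^{-P}$ in time $N(P+\log N)^{O(1)}$ \cite{Sch}.

\subsection{Normal bases and invertible circulant matrices}
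We identify $C(n,p)$ with the group of units of $\bbF_p[X]/(X^n-1)$, and let $X$ act on $\bbF_{p^n}$ as the map $x\mapsto x^p$. An element $\theta$ is normal exactly when it generates this module, and the normal elements are then the $c\theta$ with $c\in C(n,p)$. Let $C'(n,p)$ be the subgroup defined by $c(1)=1$.

We say that an algorithm {\em constructs a normal basis with multiplication cost $M$\/} if it outputs
\begin{itemize}
\item the minimal polynomial over $\bbF_p$ of a normal element $\theta$ of $\bbF_{p^n}$, and
\item a table with which the coordinates of $xy$ in the basis $(\theta^{p^j})_j$ can be computed from those of $x$ and $y$ in time $M$.
\end{itemize}
For normal $\theta$ the sequence $(\Tr\theta^\nu)_{\nu\geq1}$ is nonzero, and it is annihilated by the irreducible minimal polynomial of $\theta$. Hence that polynomial can be found in time $O^*(n)$ from the first $2n$ terms.

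\subsection{Lifts}
Let $L\subset\bbR$ be a cyclic extension of $\bbQ$ of degree $N$, and let $\sigma$ generate its Galois group. For an algebraic integer $\theta\in L$, put
\[
\theta_j=\sigma^j\theta,\qquad \rho_s=\sum_{j\in\bbZ_N}\theta_j\zeta_N^{js},\qquad \Lambda=\sum_{j\in\bbZ_N}\bbZ\theta_j .
\]
We call $(L,\sigma,\theta)$ a {\em lift of degree $N$\/} if it comes with a positive integer $d$ prime to $p$ such that
\begin{enumerate}
\item[(L1)] $|\rho_s|\geq1$ for all $s\in\bbZ_N$;
\item[(L2)] $d$ and all the products $d\theta_i\theta_j$ lie in $\Lambda$.
\end{enumerate}
Its {\em height\/} is $H=\max(2,d,|\theta_0|,\ldots,|\theta_{N-1}|)$. By (L1) the matrix $(\theta_{i+j})$ is invertible, so the $\theta_j$ form a basis of $L$. For $x=\sum_jx_j\theta_j$ with $x_j\in\bbQ$, we have
\begin{equation}\label{Edft}
\sum_i\sigma^i(x)\,\zeta_N^{is}=\rho_s\sum_jx_j\zeta_N^{-js}\qquad(s\in\bbZ_N).
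\end{equation}
By (L2), $R=\Lambda[1/d]$ is a ring. The {\em residue algebra\/} $A=R/pR$ has the images $\bar\theta_j$ as a basis over $\bbF_p$. We call the lift {\em inert\/} if $A$ is a field on which $\sigma$ acts as $x\mapsto x^p$. In that case the $\bar\theta_j$ form a normal basis of $\bbF_{p^N}$.

Replacing $\theta$ by a conjugate does not change the structure constants of $A$. So when we approximate the numbers $\theta_j$, we allow a cyclic shift of their indices.

Two lifts $(L',\sigma',\theta')$ and $(L'',\sigma'',\theta'')$ of coprime degrees have a {\em product}, namely $(L'L'',(\sigma',\sigma''),\theta'\theta'')$ with $d=d'd''$. By the Chinese remainder theorem, each $\rho_s$ is a product $\rho'_{s'}\rho''_{s''}$, and the residue algebra is $A'\otimes A''$. So the product is a lift of height at most $H'H''$, and it is inert if both factors are.

\subsection{Gauss periods}\label{Sper}
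Let $N$ be a prime power, and let $r=Nk+1\neq p$ be a prime with $k$ even. Let $w\in\bbF_r^*$ have order $N$, and define $\ind x\in\bbZ_N$ for $x\in\bbF_r^*$ by $x^k=w^{\ind x}$. The {\em Gauss periods\/}
\[
\eta_j=\sum_{\ind x=j}\ee(x/r)\qquad(j\in\bbZ_N)
\]
form a $\bbZ$-basis of the ring of integers of the subfield $L$ of degree $N$ of $\bbQ(\zeta_r)$. This field is real since $k$ is even, and its Galois group is generated by $\sigma:\eta_j\mapsto\eta_{j+1}$. The numbers $\rho_s$ for $\theta=\eta_0$ are the Gauss sums
\[
g_s=\sum_{x\neq0}\chi^s(x)\ee(x/r),\qquad\mbox{where }\chi(x)=\zeta_N^{\ind x}.
\]
Here $g_0=-1$, and $|g_s|=\sqrt r$ for $s\neq0$. Thus $(L,\sigma,\eta_0)$ is a lift with $d=1$ and $H\leq r$. The Frobenius automorphism at $p$ is $\sigma^{\ind p}$.

Now let $q=\ell^a>1$ with $\ell$ prime. We call $r$ {\em admissible for $q$\/} in the following two situations.
\begin{enumerate}
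\item[(A1)] $(\ell,p)\neq(2,2)$, $N=q$, and $p^{(r-1)/\ell}\not\equiv1\bmod r$. Then $w=p^k$ has order $N$ and $\ind p=1$, so the lift is inert.
\item[(A2)] $\ell=p=2$, $N=2q$, and $2^{(r-1)/4}\not\equiv1\bmod r$. As $r\equiv1\bmod8$, we have $2^{(r-1)/4}\equiv-1$. So $w=2^{k/2}$ has order $N$, and $\ind 2=2$.
\end{enumerate}
The second situation is needed because $2$ is a square modulo every prime $r\equiv1\bmod8$.

\subsection{Periods of prime power conductor}
An odd prime $\ell\neq p$ is a {\em Wieferich prime\/} (to base $p$) if $p^{\ell-1}\equiv1\bmod\ell^2$.

\begin{lem}\label{Lwild}
Let $q=\ell^a$, where $\ell\neq p$ is an odd prime that is not a Wieferich prime. Then there is an inert lift of degree $q$ and height $q^3$. Its conjugates $\theta_j$ can be computed within $2^{-P}$ in time $O^*(q)P^{O(1)}$, where $n=q$ in the $O^*$-notation.
\end{lem}
\begin{proof}
Let $T=\{x^q\mid 1\leq x<\ell\}$ be the subgroup of order $\ell-1$ of $\bbZ_{\ell q}^*$, and let $L$ be its fixed field in $\bbQ(\zeta_{\ell q})$. This field is real, and its Galois group $\bbZ_{\ell q}^*/T$ is cyclic of order $q$. By the assumption on $\ell$, this group is generated by the Frobenius automorphism $\sigma$ at $p$. Put
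\[
\theta=1+\sum_{i=1}^a\xi_i,\qquad \xi_i=\sum_{t\in T}\ee(t/\ell^{i+1}).
\]
Let $\psi$ be the character of $\bbZ_{\ell q}^*/T$ with $\psi(p)=\zeta_q^s$, and let its order be $\ell^h$. The contribution of $\xi_i$ to $\rho_s$ is $\sum_{x\in\bbZ_{\ell q}^*}\psi(x)\ee(x/\ell^{i+1})$. For $h\geq1$ the conductor of $\psi$ is $\ell^{h+1}$. So the contribution vanishes unless $i=h$, and then it is $\ell^{a-h}$ times a primitive Gauss sum modulo $\ell^{h+1}$. Hence $\rho_0=q$, and $|\rho_s|^2=\ell^{2a-h+1}$ for $s\neq0$.

This proves (L1), and shows that every $q^2/\rho_s$ is an algebraic integer. By (\ref{Edft}), the coordinates of any algebraic integer of $L$ lie in $q^{-3}\bbZ$. So (L2) holds with $d=q^3$, and $R$ is the ring of integers of $L$ with $\ell$ inverted. Therefore the lift is inert. Since $|\theta_j|\leq q$, its height is $q^3$.

Finally, $\sigma^j$ is given by the residue $1+\ell y\equiv(p^{1-q})^j\bmod\ell q$, and it sends $\xi_i$ to
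\[
\sum_{t\in T}\ee(t/\ell^{i+1})\,\ee(ty/\ell^i).
\]
One DFT of length $\ell^i$ gives these sums for all $y$.
\end{proof}

\section{Main results}
Let $C$ be the absolute constant from the proof of Theorem~\ref{Tgood}(i). We call a prime power $q=\ell^a$ {\em good\/} (for $p$) if Lemma~\ref{Lwild} applies to it, or if it has an admissible prime $r=Nk+1$ with
\begin{equation}\label{Ek}
k\leq Cq(\log2pq)^4 .
\end{equation}
Otherwise $q$ is {\em bad}. We write $b(n)$ for the product of the bad prime powers $q$ that divide $n$ exactly, that is, with $q\mid n$ and $\gcd(q,n/q)=1$.

\begin{teor}\label{Tmain}
Let $\eps>0$. There is a deterministic algorithm that constructs a normal basis of $\bbF_{p^n}$ for every prime $p$ and every $n\geq1$, and that has the following properties.
\begin{enumerate}
\item[(i)] Under GRH, its running time is $O^*(n^{1+\eps})$ and the multiplication cost is $O^*(n)$, for all $n$ and $p$.
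\item[(ii)] The same bounds hold unconditionally if $n$ is odd, prime to $p$, and not divisible by a Wieferich prime.
\item[(iii)] Unconditionally, for fixed $p$ and any fixed $K>0$, the running time and the multiplication cost are $O(n^{1+\eps})$ for all but $O(X(\log X)^{-K})$ integers $n\leq X$.
\end{enumerate}
\end{teor}

Part (iii) covers almost all prime degrees as well. For $p=2$, the only Wieferich primes below $6.7\cdot10^{15}$ are $1093$ and $3511$ \cite{DK}. In case (ii) we have $b(n)=1$ by definition, so Theorem~\ref{Tmain} is an immediate consequence of the next two results.

\begin{teor}\label{Talg}
Let $\eps>0$. A normal basis of $\bbF_{p^n}$ with multiplication cost $O^*(n\,b(n)^2)$ can be constructed in time $O^*(n^{1+\eps})$, plus an additional time $(p\,b(n))^{O(1)}$ if $b(n)>1$.
\end{teor}

\begin{teor}\label{Tgood}
{\rm(i)} Under GRH, every prime power is good for every $p$.

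{\rm(ii)} Unconditionally, for fixed $p$ and fixed $\delta,K>0$, the number of $n\leq X$ with $b(n)>n^\delta$ is $O(X(\log X)^{-K})$.
\end{teor}

The same methods reach all the other normal bases. Recall from \cite{CHP} that $C'(n,p)/\langle X\rangle$ is isomorphic to the critical group of $\mathrm{DB}(n,p)$.

\begin{cor}\label{Call}
Suppose that $b(n)=1$, and let $\theta$ be the normal element of Theorem~\ref{Talg}. For any given $c\in C(n,p)$, the normal basis generated by $c\theta$ can be constructed in time $O^*(n^{1+\eps})$, with multiplication cost $O^*(n)$. As $c$ runs through $C'(n,p)/\langle X\rangle$, each normal basis whose elements have trace $\Tr\theta$ occurs exactly once.
\end{cor}

The proofs proceed in four steps. In Section~\ref{Scomp} we approximate the Gauss periods in time about $N+k$, instead of $Nk$. In Section~\ref{Sarith} we show that, for any lift, such approximations suffice to multiply and to compute traces of powers in the residue algebra. Section~\ref{Sproof} combines these to prove Theorem~\ref{Talg} and Corollary~\ref{Call}. Theorem~\ref{Tgood} is proved in Section~\ref{Sgood}.

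\section{Computing the Gauss periods}\label{Scomp}
We keep the notation of Section~\ref{Sper}, and write $\zeta=\zeta_N$. For positive integers $a,b$, define
\[
J_{a,b}(X)=\sum_{x\in\bbF_r\setminus\{0,1\}}X^{a\ind x+b\ind(1-x)}\ \in\ \bbZ[X]/(X^N-1).
\]

\begin{lem}\label{Ljac}
After a precomputation taking time $(N+k)(\log r)^{O(1)}$, each $J_{a,b}$ with $a,b\leq N$ can be computed exactly in time $N(\log r)^{O(1)}$.
\end{lem}
\begin{proof}
Evaluate the polynomial $\prod_{i=1}^k(X+i)\in\bbF_r[X]$ at the points $jk$ with $0\leq j<N$. Successive products of these values give $(jk)!\bmod r$ for $0\leq j\leq N$. These residues are nonzero, since $Nk<r$. This is the precomputation.

Let $s\in\bbZ_N$, and let $\alpha,\beta\in\{1,\ldots,N\}$ be congruent to $as$ and $bs$ modulo $N$. In $\bbF_r$ we have
\[
J_{a,b}(w^s)=\sum_{x\in\bbF_r}x^{k\alpha}(1-x)^{k\beta}
=\sum_{i=0}^{k\beta}(-1)^i\binom{k\beta}{i}\sum_{x\in\bbF_r}x^{k\alpha+i}.
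\]
The inner sum is $-1$ if $kN$ divides $k\alpha+i$, and is $0$ otherwise. Since $k$ is even, we obtain
\[
J_{a,b}(w^s)=
\begin{cases}
-2&\mbox{if $\alpha=\beta=N$},\\[2pt]
-\binom{k\beta}{k(N-\alpha)}&\mbox{otherwise}.
\end{cases}
\]
The binomial coefficient is zero if $\alpha+\beta<N$, and otherwise it is determined by three of the stored factorials. Interpolation at the $N$ points $w^s$ now gives $J_{a,b}$ modulo $r$. Its coefficients are nonnegative integers with sum $r-2$, so this determines them exactly.
\end{proof}

\begin{prop}\label{Pper}
Given $N$, $r$ and $w$, the periods $\eta_j$ can be computed within $2^{-P}$, up to a cyclic shift, in time $(N+k)(P+\log r)^{O(1)}$.
\end{prop}
\begin{proof}
Write $g_s=|g_s|\,\ee(\varphi_s)$ with $\varphi_s\in\bbR/\bbZ$, so that $\varphi_0=1/2$. Since $\eta_j=N^{-1}\sum_sg_s\zeta^{-js}$ and the absolute values $|g_s|$ are known, it suffices to approximate the $\varphi_s$. Put
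\[
c_{a,b}(s)=\varphi_{as}+\varphi_{bs}-\varphi_{(a+b)s}.
\]
If one of $as$, $bs$, $(a+b)s$ is zero in $\bbZ_N$, then $c_{a,b}(s)=1/2$; here we use that $g_ug_{-u}=r$ for $u\neq0$, as $\chi(-1)=1$. Otherwise, the relation between Gauss and Jacobi sums \cite[Ch.~2]{BEW} gives
\[
J_{a,b}(\zeta^s)=g_{as}g_{bs}/g_{(a+b)s}=\sqrt r\,\ee(c_{a,b}(s)).
\]
So Lemma~\ref{Ljac} and one DFT give all $N$ values of $c_{a,b}$, within any prescribed error $\delta$.

For an integer $m\geq1$, put
\begin{equation}\label{Edune}
v_m(s)=m\varphi_s-\varphi_{ms}.
\end{equation}
Then $v_1=0$ and $v_{a+b}=v_a+v_b+c_{a,b}$. Following the binary expansion of $m\leq N$, we obtain all values of $v_m$ from $O(\log N)$ functions $c_{a,b}$, with error at most $m\delta$.

The value $v_N(1)=N\varphi_1-1/2$ determines $\varphi_1$ up to a multiple $h/N$. Replacing every $\varphi_s$ by $\varphi_s+hs/N$ leaves all $v_m$ unchanged, and it shifts the periods cyclically. So we may assume that we have an approximation to $\varphi_1$.

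Suppose that $\varphi_s$ is known for all $s$ in a set $S\subseteq\bbZ_N$. Then (\ref{Edune}) gives it on $S\cup mS$. Write $N=\ell^e$. The group $\bbZ_N^*$ is generated by a primitive root, found by exhaustive search, if $\ell$ is odd, and by $5$ and $-1$ if $\ell=2$. Start with $S=\{1\}$. For each generator $\gamma$, let $m$ run through the least positive residues of $\gamma^{2^i}$ with $2^i\leq N$. Then take $m=\ell$ a total of $e$ times. After these $O(\log N)$ rounds we have $S=\bbZ_N$.

One round turns an error $\delta'$ into at most $N(\delta'+\delta)$. It is therefore enough to take $\log(1/\delta)=O(P+(\log r)^2)$. In all we use $O((\log N)^2)$ polynomials $J_{a,b}$, and the time bound follows.
\end{proof}

\begin{rem}
The sand dune group $\Sigma(N,m)$ of \cite{CHP} has generators $e_s$, with $e_0=0$, and relations $me_s=e_{ms}$. So (\ref{Edune}) is the inhomogeneous form of these relations. For a single $m\geq2$, it determines the Gauss sums up to a character of $\Sigma(N,m)$. The ambiguity $hs/N$ that remains at the end consists of the characters that are trivial on the critical group of $\mathrm{DB}(N,m)$.
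\end{rem}

\section{Arithmetic in the residue algebra}\label{Sarith}
We need a fast way to compute many moments of a finite set of points. We use the convention $0^0=1$.

\begin{lem}\label{Lmom}
Fix $t\geq1$. Let $B\geq2$, and let $w_1,\ldots,w_N\in\bbZ^t$ be points with coordinates of at most $P$ bits, where $N\leq B^t$. Then all the integers
\[
M(\nu_0,\ldots,\nu_{t-1})=\sum_{i=1}^N\prod_{j=0}^{t-1}w_{ij}^{\nu_j}\qquad(0\leq\nu_j<B)
\]
can be computed in time $O_t(B^t(BP)^c)$, where $c$ does not depend on $t$.
\end{lem}
\begin{proof}
We first compute the moments modulo a prime $v\leq V$, where $V\geq B$. Make an array indexed by $\bbF_v^t$ that counts the points in each residue class. Then apply the $B\times v$ matrix $(x^\nu)_{\nu,x}$ along each of the $t$ coordinates in turn. Apart from reducing the points, this takes $O_t(V^{t+1})$ operations in $\bbF_v$.

Next, suppose that all coordinates lie in $[0,U)$. Then the moments lie in $[0,NU^{tB}]$. By Chebyshev's estimate for the product of the primes, they are determined by their residues modulo the primes $v\leq V$, for some $V=O_t(B\log U)$.

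In general we have $|M|\leq N2^{tBP}$. So the moments are determined by their residues modulo the primes $u\leq U$, for some $U=O_t(BP)$. Modulo $u$ they agree with the moments of the points reduced to $[0,u)^t$, to which the previous paragraph applies.

There are at most $UV$ pairs $(u,v)$, and $V^{t+1}=O_t(B^{t+1}(\log BP)^{t+1})=O_t(B^{t+2}P)$. The reductions and the Chinese remaindering cost $O_t((BP)^c)$ for each point and each moment.
\end{proof}

\begin{prop}\label{Parith}
Consider a lift of degree $N$ and height at most $H$, with residue algebra $A$. Put $Z=NpH$. Elements of $A$ are given by their coordinates in the basis $(\bar\theta_j)$.
\begin{enumerate}
\item[(a)] Given $d$ and the $\theta_j$ to $O(\log Z)$ bits, two elements of $A$ can be multiplied in time $N(\log Z)^{O(1)}$.
\item[(b)] Fix $t\geq1$. Given $d$ and the $\theta_j$ to $O_t(N^{1/t}\log Z)$ bits, and given $y\in A$, the traces $\Tr_{A/\bbF_p}(y^\nu)$ for $1\leq\nu\leq2N$ can be computed in time $O_t(N^{1+c/t}(\log Z)^c)$, where $c$ is absolute.
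\end{enumerate}
\end{prop}
\begin{proof}
(a) Represent the two elements by $x,y\in\Lambda$ with coordinates in $[0,p)$. By (\ref{Edft}), two DFTs and a multiplication by the $\rho_s$ take the coordinates of $x$ to its conjugates $\sigma^i(x)$. Do the same for $y$, and multiply pointwise to get the conjugates of $xy$. Now use (\ref{Edft}) backwards to get the coordinates of $xy$.

All the numbers that occur are of size $Z^{O(1)}$, and by (L1) we divide only by numbers of absolute value at least $1$. So errors grow by a factor $Z^{O(1)}$ at most, and $O(\log Z)$ bits give the coordinates within $1/(3d)$. By (L2) they lie in $d^{-1}\bbZ$. We therefore recover them exactly by rounding, and then reduce them modulo $p$.

(b) Let $B=\lceil(2N+1)^{1/t}\rceil$. Using (a) and repeated squaring, compute $y^{B^j}\in A$ for $0\leq j<t$. Represent these elements by $\beta_j\in\Lambda$ with coordinates in $[0,p)$. The real numbers $z_{ij}=\sigma^i(\beta_j)$ satisfy $|z_{ij}|\leq Z$.

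Write $\nu=\sum_j\nu_jB^j$ with $0\leq\nu_j<B$. Then $\prod_j\beta_j^{\nu_j}\in R$ reduces to $y^\nu$. Since $R$ is free over $\bbZ[1/d]$, taking traces commutes with reduction modulo $p$. So $\Tr_{A/\bbF_p}(y^\nu)$ is the residue of
\[
T_\nu=\Tr_{L/\bbQ}\prod_j\beta_j^{\nu_j}=\sum_i\prod_jz_{ij}^{\nu_j},
\]
which is an integer because the $\beta_j$ are algebraic integers.

Using (\ref{Edft}), compute integers $w_{ij}$ with $|w_{ij}-2^Pz_{ij}|\leq1$. Each product in $T_\nu$ has fewer than $tB$ factors, so
\[
\Bigl|T_\nu-2^{-P\sum_j\nu_j}\sum_i\prod_jw_{ij}^{\nu_j}\Bigr|\leq NtB(Z+1)^{tB}2^{-P}.
\]
The right-hand side is less than $1/2$ for some $P=O_t(B\log Z)$. Thus Lemma~\ref{Lmom} and rounding give all the $T_\nu$. Since $B^t=O_t(N)$, the time bound follows.
\end{proof}

\section{Construction of the normal basis}\label{Sproof}
\begin{proof}[Proof of Theorem~\ref{Talg}]
Factor $n$ by trial division. For each prime power $q$ that divides $n$ exactly, test whether Lemma~\ref{Lwild} applies. If it does not, try all $k$ in the range (\ref{Ek}). In time $O^*(n)$ this finds $b=b(n)$, and a lift for each good $q$.

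Put $m=n/b$, and take the product of these lifts. (If $m=1$, we take $L=\bbQ$ and $\theta=1$.) Its height satisfies $\log H=O^*(1)$. By Lemma~\ref{Lwild}, Proposition~\ref{Pper} and (\ref{Ek}), its conjugates can be computed to $P$ bits in time $O^*(m)P^{O(1)}$. Fix $t$ large in terms of $\eps$. Then Proposition~\ref{Parith} lets us multiply in the residue algebra in time $O^*(m)$. It also gives the traces of the powers of any element in time $O^*(m^{1+\eps})$, including the cost of the approximations.

We first construct a normal basis of $\bbF_{p^m}$. If (A2) is not used, then the product lift is inert of degree $m$. So $\bar\theta_0$ is normal, and the traces of its powers give its minimal polynomial.

Suppose now that (A2) is used. Then $p=2$ and $m=qm'$, where $q$ is a power of $2$ and $m'$ is odd. The residue algebra is $A\otimes A'$. Here $A'=\bbF_{2^{m'}}$ has a normal basis $(\bar\theta'_j)$, and $A$ comes from Gauss periods of degree $2q$. The Frobenius automorphism at $2$ is $\tau=\sigma^2$, which has order $q$. So $A$ is a product of two copies of $\bbF_{2^q}$, and $\tau$ acts on $A$ as squaring.

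The element $\omega=\sum_{i=0}^{q-1}\tau^i\bar\eta_0$ is fixed by $\tau$, so it is idempotent. It is neither $0$ nor $1=\sum_j\bar\eta_j$. Hence $\omega A\cong\bbF_{2^q}$. Using Proposition~\ref{Parith}(a), write
\[
\omega\bar\eta_0=f_0(\tau)\bar\eta_0+f_1(\tau)\bar\eta_1,\qquad f_0,f_1\in\bbF_2[X]/(X^q-1).
\]
Applying $\sum_{i=0}^{q-1}\tau^i$ gives $\omega=f_0(1)\omega+f_1(1)\sigma\omega$, so $f_0(1)=1$. As $X^q-1=(X-1)^q$, the element $f_0$ is a unit. Put $h=f_1/f_0$ and
\[
\alpha=f_0(\tau)^{-1}(\omega\bar\eta_0)=\bar\eta_0+h(\tau)\bar\eta_1\in\omega A.
\]
For every $x\in\bbF_2[X]/(X^q-1)$ we have $x(\tau)\alpha=x(\tau)\bar\eta_0+(xh)(\tau)\bar\eta_1$. So $\alpha$ is normal in $\omega A$. We pass from its normal basis to the basis $(\bar\eta_j)$ by multiplying by $h$, and we return by reading off the coordinates of even index.

It follows that $\alpha\otimes\bar\theta'_0$ is normal in the field $F=\omega A\otimes A'\cong\bbF_{2^m}$, and that both conversions between $F$ and $A\otimes A'$ take time $O^*(m)$. For $y\in F$ and $\nu\geq1$, the traces of $y^\nu$ in $F$ and in $A\otimes A'$ agree, since $y$ annihilates the complementary factor. So here too we obtain the multiplication and the minimal polynomial within the stated bounds.

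This proves the theorem if $b=1$. If $b>1$, let $\theta$ denote the normal element of $\bbF_{p^m}$ just found. Construct $\bbF_{p^b}$ by \cite{Sho}, a normal element $\beta$ by \cite{Len}, and the minimal polynomial and multiplication table of $\beta$ by linear algebra. This takes time $(pb)^{O(1)}$. Since $\gcd(m,b)=1$, the element $\theta\otimes\beta$ is normal in $\bbF_{p^m}\otimes\bbF_{p^b}=\bbF_{p^n}$.

A product in this basis takes $b^2$ multiplications and $O(b^3)$ linear operations in $\bbF_{p^m}$, which costs $O^*(nb^2)$. Finally, $\Tr(\theta\otimes\beta)^\nu=\Tr(\theta^\nu)\Tr(\beta^\nu)$. Both sequences on the right satisfy known linear recurrences, so power series division gives $2n$ terms of each in time $O^*(n)$. These determine the minimal polynomial of $\theta\otimes\beta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Call}]
The element $x(X)\,c\theta$ has coordinate vector $xc$ in the basis generated by $\theta$. So the changes of basis are multiplications by $c$ and $c^{-1}$ modulo $X^n-1$. The traces of the powers of $c\theta$ are computed as above. For the last claim, note that $\Tr(c\theta)=c(1)\Tr\theta$ with $\Tr\theta\neq0$, and that $c\theta$ and $c'\theta$ are conjugate exactly when $c'/c\in\langle X\rangle$.
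\end{proof}

\section{The supply of good prime powers}\label{Sgood}
\begin{proof}[Proof of Theorem~\ref{Tgood}(i)]
Let $q=\ell^a$, and let $N$ be as in (A1) or (A2). Put $E_1=\bbQ(\zeta_{2N})$. Put $E_2=E_1(p^{1/\ell})$ in case (A1), and $E_2=E_1(2^{1/4})$ in case (A2). Both fields are Galois over $\bbQ$, have degree $q^{O(1)}$, and are unramified outside $2\ell p$.

Moreover, $E_2\neq E_1$. Indeed, if $\ell$ is odd or we are in case (A2), then the radical generates a non-normal extension of $\bbQ$, so it lies in no abelian field. If $\ell=2$ and $p$ is odd, then $p$ ramifies in $E_2$ but not in $E_1$.

A prime $r\nmid2\ell p$ is admissible exactly when it splits completely in $E_1$ but not in $E_2$. We use the effective Chebotarev theorem together with the standard bound for discriminants \cite[Th\'eor\`eme~4 and Proposition~6]{Ser}. Under GRH these show that, for $E=E_1$ or $E_2$, the number of primes up to $x$ that split completely in $E$ is
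\[
\Li(x)/[E:\bbQ]+O(\sqrt x\log(pqx)),
\]
with an absolute implied constant. As $[E_1:\bbQ]\leq2q$, the number of admissible primes up to $x$ is at least
\[
\Li(x)/(4q)-O(\sqrt x\log(pqx)).
\]
This is positive for $x=Cq^2(\log2pq)^4$ if $C$ is a sufficiently large absolute constant. Such a prime satisfies (\ref{Ek}).
\end{proof}

For part (ii) we need primes $r\equiv1\bmod\ell$ that are smaller than $\ell^2$ by a power of $\ell$. This is beyond the range of the Bombieri--Vinogradov theorem. We use the following case of Mikawa's theorem on primes in progressions to almost all moduli.

\begin{teor}[Mikawa \cite{Mik}]\label{Tmik}
Fix $32/17<\kappa<2$ and $K>0$. For all but $O(Q(\log Q)^{-K})$ integers $m\in(Q,2Q]$, the number of primes $r\leq(2Q)^\kappa$ with $r\equiv1\bmod m$ is $\gg Q^{\kappa-1}/\log Q$.
\end{teor}

\begin{proof}[Proof of Theorem~\ref{Tgood}(ii)]
Fix $\kappa=39/20$, and let $Q$ be large in terms of $p$. Let $\mathcal B$ be the set of bad primes $\ell\in(Q,2Q]$ that are not exceptional in Theorem~\ref{Tmik}. Let $\ell\in\mathcal B$, and let $r=\ell k+1\leq(2Q)^\kappa$ be prime. Then $k$ is even, $r\neq p$, and $k\leq Y=4Q^{\kappa-1}$, so (\ref{Ek}) holds. Since $\ell$ is bad, $r$ is not admissible, which means that $r$ divides $p^k-1$.

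So every such $r$ divides $\prod_{k\leq Y}(p^k-1)$, and this product has at most $Y^2\log_2p$ prime divisors. Each $r$ belongs to only one $\ell$, because $r<Q^2$. Therefore
\[
|\mathcal B|\,Q^{\kappa-1}/\log Q\ll Y^2\log p,\qquad\mbox{that is,}\qquad|\mathcal B|\ll_p Q^{\kappa-1}\log Q .
\]
There are $O(\sqrt Q)$ proper prime powers in $(Q,2Q]$. Hence, for every $K$, this interval contains $O(Q(\log Q)^{-K})$ bad prime powers. It follows that
\begin{equation}\label{Econv}
\sum_{q\ \mathrm{bad}}\frac{(\log q)^j}{q}<\infty\qquad\mbox{for every $j\geq1$.}
\end{equation}

Now expand $(\log b(n))^j$ as a sum over the $j$-tuples of bad prime powers that divide $n$ exactly. If the distinct entries of a tuple are $q_1,\ldots,q_h$, then it occurs for at most $X/(q_1\cdots q_h)$ integers $n\leq X$. By (\ref{Econv}),
\[
\sum_{n\leq X}(\log b(n))^j=O(X).
\]
If $\sqrt X<n\leq X$ and $b(n)>n^\delta$, then $\log b(n)>\frac12\delta\log X$. So there are $O(X(\log X)^{-j})$ such $n$, and we take $j\geq K$.
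\end{proof}

\end{document}
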